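\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Hard edge universality]{Hard edge universality for multiple orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C05; 60B20; 33C45; 33C60}
\keywords{Multiple orthogonal polynomials, Christoffel--Darboux kernel, Nikishin systems, Meijer $G$-kernel, Cauchy matrix chain}

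\begin{document}

\begin{abstract}
We find the scaling limit of the Christoffel--Darboux kernel of a Nikishin system at a point where the consecutive supports touch. For any number of measures the limit is a Meijer $G$-kernel, provided each generating measure has a density asymptotic to a power at that point. Neither analyticity nor global regularity is needed. The result extends to varying weights and to all levels of the underlying particle system. In particular, the Cauchy matrix chain of any length has a universal hard edge limit, as predicted by Bertola and Bothner.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:1}

Consider a measure $\mu$ on $(0,\infty)$, its orthonormal polynomials $p_k$, and the kernel $K_n(x,y)=\sum_{k<n}p_k(x)p_k(y)$. If $\ud\mu=x^a h(x)\ud x$ near the origin, then $K_n$, magnified around the origin, tends to the Bessel kernel. For analytic $h$ this follows from Riemann--Hilbert analysis \cite{KV}. Lubinsky \cite{Lub} needed only that $\mu$ is regular and that $h$ is positive and continuous at the endpoint. Eichinger, Luki\'c and Woracek \cite{ELW} found a purely local condition which is necessary and sufficient. The last two results rest on the fact that $K_n$ is the reproducing kernel of a Hilbert space. Our aim is a local theorem for multiple orthogonal polynomials, whose kernel does not have this property.

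Let $\ud\mu_j=w_j\ud\mu$ for $1\le j\le r$, and let $\calP_m$ be the space of polynomials of degree at most $m$. For a multi-index $\vec n=(n_1,\ldots,n_r)$, the type II polynomial $P_{\vec n}$ is monic of degree $|\vec n|=n_1+\cdots+n_r$ and orthogonal in $L^2(\mu)$ to the space $\sum_j\calP_{n_j-1}w_j$. The type I function $Q_{\vec n}$ belongs to this space, is orthogonal to $\calP_{|\vec n|-2}$, and satisfies $\int x^{|\vec n|-1}Q_{\vec n}\ud\mu=1$. The \emph{Christoffel--Darboux kernel} is
\begin{equation} \label{eq:CD}
 K_{\vec n}(x,y)=\sum_{\ell=0}^{|\vec n|-1}P_{\vec n_\ell}(x)\,Q_{\vec n_{\ell+1}}(y),
\end{equation}
where $(\vec n_\ell)$ is any increasing lattice path of normal indices from $\vec 0$ to $\vec n$. \'Swiderski and Van Assche \cite{SVA} identified the weak limit of $|\vec n|^{-1}K_{\vec n}(x,x)\ud\mu$ for Angelesco and AT systems. They asked about the pointwise behaviour of the kernel, and left its scaling limits aside.

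We study \emph{Nikishin systems} whose generating measures live alternately on the two half-lines. After reflecting every second one, we have measures $\sigma_1,\ldots,\sigma_r$ on $(0,\infty)$, and
\begin{equation} \label{eq:Nik}
 \mu=\sigma_1,\qquad w_1=1,\qquad
 w_j(x)=\int\!\cdots\!\int\frac{\ud\sigma_2(t_2)\cdots\ud\sigma_j(t_j)}{(x+t_2)(t_2+t_3)\cdots(t_{j-1}+t_j)} .
\end{equation}
This is also the geometry behind the Jacobi--Pi\~neiro polynomials. The density of $\sigma_j$ will behave like $x^{a_j}$ at the origin. Throughout the paper
\begin{equation} \label{eq:a}
 a_i+\cdots+a_j>-1 \quad (1\le i\le j\le r),\qquad \alpha_j=a_1+\cdots+a_j .
\end{equation}
These inequalities make the integrals in \eqref{eq:Nik} and the masses of the $\mu_j$ converge at the origin. The \emph{Meijer $G$-kernel} of Kuijlaars and Zhang \cite{KZ} is
\begin{equation} \label{eq:G}
 \calK(x,y)=\int_0^1\phi(tx)\psi(ty)\ud t,
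\end{equation}
where
\[
 \phi(x)=\sum_{m=0}^\infty\frac{(-x)^m}{m!\prod_j\Gamma(m+\alpha_j+1)},\qquad
 \psi(y)=\frac1{2\pi i}\int\frac{\prod_j\Gamma(s+\alpha_j)}{\Gamma(1-s)}\,y^{-s}\ud s ,
\]
and the contour is a positively oriented loop from $-\infty$ around all the poles. For $r=1$ this is the Bessel kernel. We write $\Lambda(s)=\int_0^s\calK(x,x)\ud x$.

\begin{theorem} \label{thm:A}
Let $\sigma_1,\ldots,\sigma_r$ be measures on $(0,\infty)$, each with a finite exponential moment. Suppose that near the origin
\[
 \ud\sigma_j=x^{a_j}h_j(x)\ud x,\qquad 0<\lim_{x\to0}h_j(x)<\infty .
\]
For $n_1\ge\cdots\ge n_r$ let $K_{\vec n}$ be the kernel of the system \eqref{eq:Nik}, and define $\tau=\tau_{\vec n}$ by $\int_0^\tau K_{\vec n}(x,x)\ud\mu=\Lambda(1)$. Then, as $n_r\to\infty$, we have $\tau\to0$ and
\[
 h_1(0+)\,\tau^{1+a_1}y^{a_1}K_{\vec n}(\tau x,\tau y)\longrightarrow\calK(x,y)
\]
uniformly on compact subsets of $\CC\times(0,\infty)$.
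\end{theorem}

Away from the origin the measures may have gaps, atoms and singular parts. The ratios $n_i/n_j$ need not converge or stay bounded, and the weak limit studied in \cite{SVA} need not exist.

Meijer $G$-kernels have been obtained for exactly solvable ensembles \cite{Bor,BGS,FW,KZ}. They have also been obtained by Riemann--Hilbert methods, for a Cauchy chain of three matrices with Laguerre weights \cite{BB} and for Muttalib--Borodin ensembles with real analytic one-cut potentials \cite{KM,Mol,Wang,WZ}. We know of no earlier result for $r\ge2$ that allows non-analytic weights.

Theorem~\ref{thm:A} is a special case of a result on particle systems. Given $N_1\ge\cdots\ge N_r\ge1$, a \emph{configuration} $X$ consists of $r$ levels $x_j=(x_{j,1}<\cdots<x_{j,N_j})$ of positive numbers. We call $l$ the \emph{label} of $x_{j,l}$. The \emph{Nikishin ensemble} (see \cite{Kui}) is the probability measure
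\begin{equation} \label{eq:ens}
 \ud\Pb=\frac1Z\prod_{j=1}^r\Delta(x_j)^2\prod_{j=1}^{r-1}\prod_{k,l}\frac1{x_{j,k}+x_{j+1,l}}\prod_{j,l}\ud\sigma_j(x_{j,l}),
\end{equation}
where $\Delta$ is the Vandermonde determinant and we assume $0<Z<\infty$. Its first level has a correlation kernel $K$, defined in \eqref{eq:Kdef} below. In the setting of Theorem~\ref{thm:A}, with $N_j=n_j+\cdots+n_r$, it equals \eqref{eq:CD}. Let $\calN_j(s)$ be the number of points of level $j$ in $(0,s]$.

We consider sequences $(\Pb_n)$ of such ensembles, in which both the numbers $N_j$ and the measures $\sigma_{j,n}$ may depend on $n$. We say that \emph{condition} (H) holds if there are $\delta_n>0$ and integers $L_n\to\infty$ such that, for every $j$:
\begin{enumerate}
\item[(H1)] $\Pb_n\big(\calN_j(\delta_n)\ge2L_n\big)\to1$;
\item[(H2)] on $(0,\delta_n]$ the measure $\sigma_{j,n}$ has a density $\sigma_{j,n}'(x)=x^{a_j}e^{-W_{j,n}(x)-U_{j,n}(x)}$, where $W_{j,n}\in C^1[0,\delta_n]$ and
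\[
 \delta_n\sup|W_{j,n}'|=o(L_n),\qquad L_n\sup|U_{j,n}|\to0 .
\]
\end{enumerate}
Thus we ask only that a window on which the weights resemble pure powers contains many points.

\begin{theorem} \label{thm:B}
For any exponents satisfying \eqref{eq:a} there is a random configuration $X^\infty=(x^\infty_{j,l})_{1\le j\le r,\,l\ge1}$, whose first level is determinantal with kernel $\calK$, with the following property. Let $(\Pb_n)$ satisfy \textup{(H)}, and define $\tau_n$ by $\Ex_n\calN_1(\tau_n)=\Lambda(1)$. Then
\begin{enumerate}[(a)]
\item the array $(\tau_n/x_{j,l})$, extended by zeros, converges to $(1/x_{j,l}^\infty)$ in distribution in $\ell^1$;
\item $\tau_nK_n(\tau_nx,\tau_ny)\,\sigma_{1,n}'(\tau_ny)\to\calK(x,y)$ uniformly on compact subsets of $\CC\times(0,\infty)$.
\end{enumerate}
\end{theorem}

When all $N_j$ are equal, \eqref{eq:ens} is the eigenvalue distribution of the Cauchy matrix chain. Bertola and Bothner \cite{BB} conjectured that its hard edge limit is a universal Meijer $G$-type process for every length $r$. Theorem~\ref{thm:B} gives the existence and the universality of the joint limit (see Section~\ref{sec:chain}). Their conjecture also contains a formula for the kernel of all levels together. We do not derive that formula, and identify the kernel only on the first level.

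For smooth weights the scale can be read off from the weak limit considered in \cite{SVA}. Set
\begin{equation} \label{eq:gamma}
 \rho=\frac1{r+1},\qquad \gamma_j=\frac{\sin\pi j\rho}{\pi\rho}.
\end{equation}

\begin{theorem} \label{thm:C}
Let $N_1\to\infty$. Suppose that on a fixed interval $(0,\delta]$ we have $\ud\sigma_{j,n}=x^{a_j}e^{-W_{j,n}}\ud x$ with $W_{j,n}\in C^1[0,\delta]$ and $\sup|W_{j,n}'|=O(N_1)$. Suppose also that for some $\theta\in(0,1)$
\begin{equation} \label{eq:theta}
 \lim_{s\to0}\limsup_{n\to\infty}\Pb_n\big(\calN_j(s)<N_1s^\theta\big)=0,\qquad 1\le j\le r .
\end{equation}
Then \textup{(H)} holds. If, moreover, $N_1^{-1}K_n(x,x)\ud\sigma_{1,n}$ converges vaguely on $[0,\infty)$ to a measure $\nu$ with $\nu([0,s])\sim C_0s^\rho$ as $s\to0$, where $C_0>0$, then
\[
 \tau_n\sim\Big(\frac{\gamma_1}{C_0N_1}\Big)^{r+1}.
\]
\end{theorem}

Our substitute for the extremal property of Christoffel functions is stochastic monotonicity. Moving the points with labels above $m$ to the right moves the first $m$ points to the right as well. Since pure powers are dilation invariant, it suffices to know the points with large labels up to a factor $1+\eps$. These are found from loop equations, which force $x_{j,l}$ to be approximately a constant times $(l/\gamma_j)^{r+1}$. The tools are known. The monotonicity is Holley's inequality \cite{Hol,KR}, and loop equations are used as in \cite{Joh}. Conditioning on the points outside a window appears in \cite{BEY} and, for the Bessel process, in \cite{MS}. Recent characterizations of the sine process by loop equations and by conditional laws are given in \cite{Ass,BH}.

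The plan is the following. Section~\ref{sec:2} collects exact properties of \eqref{eq:ens}. In Section~\ref{sec:3} we locate the points with large labels, and in Section~\ref{sec:4} we deduce that any two sequences satisfying (H) have the same edge. Section~\ref{sec:5} treats one solvable example. Theorems~\ref{thm:B} and \ref{thm:C} are proved in Section~\ref{sec:6}. Section~\ref{sec:7} contains the proof of Theorem~\ref{thm:A}, further applications, and an answer to \cite[Problem 5.3]{SVA} for our systems.

\section{Nikishin ensembles} \label{sec:2}

We put $N_{r+1}=0$ and $n_j=N_j-N_{j+1}$. The levels $0$ and $r+1$ are empty.

\subsection{The kernel} \label{sec:ker}
Let $D_r=\Delta$ and, for $x=(x_1,\ldots,x_{N_j})$,
\[
 D_j(x)=\int_{y_1<\cdots<y_{N_{j+1}}}\frac{\Delta(x)\Delta(y)}{\prod_{k,l}(x_k+y_l)}\,D_{j+1}(y)\prod_l\ud\sigma_{j+1}(y_l).
\]
The first level has density $\Delta D_1/Z$, and $D_1/\Delta>0$. The fraction under the integral is, up to sign, the Cauchy--Vandermonde determinant with columns $1,x_k,\ldots,x_k^{n_j-1}$ and $(x_k+y_l)^{-1}$. Suppose that $D_{j+1}$ is the determinant of functions $f_l$. By Andr\'eief's identity, $\pm D_j$ is then the determinant of the functions
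\begin{equation} \label{eq:rec}
 1,\,x,\,\ldots,\,x^{n_j-1},\qquad \int\frac{f_l(y)}{x+y}\ud\sigma_{j+1}(y)\quad(1\le l\le N_{j+1}),
\end{equation}
provided these integrals converge absolutely.

They do so if each $\sigma_j$ has all moments and a density $O(x^{a_j})$ near the origin. Indeed, by \eqref{eq:a} and descending induction, the functions \eqref{eq:rec} grow at most polynomially and are $O(x^{b_j-\eps})$ at the origin, where $b_j=\min_{i\ge j}(\alpha_i-\alpha_j)$. In particular $Z<\infty$. Replacing $f(y)$ by $y^lf(y)$ multiplies the integral in \eqref{eq:rec} by $(-x)^l$, modulo $\calP_{l-1}$. Hence for $n_1\ge\cdots\ge n_r$ the functions in $D_1$ span $\sum_j\calP_{n_j-1}w_j$. These indices are normal because $Z>0$.

Whenever $D_1$ is a determinant, the first level is a biorthogonal ensemble \cite{Bor,Kui}. By Cramer's rule and Andr\'eief's identity its kernel is
\begin{equation} \label{eq:Kdef}
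 K(x,y)=\frac1Z\int_{t_1<\cdots<t_{N_1-1}}\Delta(x,t)\,D_1(y,t)\prod_l\ud\sigma_1(t_l).
\end{equation}
In the case just discussed this is \eqref{eq:CD}. We take \eqref{eq:Kdef} as the definition in general, so that $\Ex\calN_1(s)=\int_0^sK(x,x)\ud\sigma_1$. Write
\[
 \omega_i(x)=\prod_{l\ne i}(x-x_{1,l}),\qquad F(y)=\prod_l(y+x_{2,l})^{-1}.
\]
For any compact interval $I\subset(0,\infty)$ containing infinitely many points of $\supp\sigma_1$ we have
\begin{equation} \label{eq:Kexp}
 K(x,y)=\Ex\sum_{i:\,x_{1,i}\in I}\frac{\omega_i(x)\,\omega_i(y)\,F(y)}{\int_I\omega_i(t)^2F(t)\ud\sigma_1(t)} .
\end{equation}
Indeed, integrating first over $x_{1,i}\in I$ cancels the denominator and leaves \eqref{eq:Kdef}.

\subsection{Concentration}
The kernel $K$ is not symmetric. Nevertheless, a count of sign changes shows that $\calN_1(s)$ is a sum of independent Bernoulli variables.

\begin{lemma} \label{lem:real}
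Let $g:(0,\infty)\to[0,1]$ be continuous and non-increasing, or the indicator function of an interval $(0,s]$. Then there are $e_l\in[0,1]$ such that
\begin{equation} \label{eq:real}
 \Ex\prod_l\big(1+t\,g(x_{1,l})\big)=\prod_l(1+te_l),\qquad t\in\CC .
\end{equation}
In particular, $\operatorname{Var}\calN_1(s)\le\Ex\calN_1(s)$. If $\Sigma=\sum_lg(x_{1,l})$ is tight along a sequence of ensembles, then $\Ex e^{t\Sigma}$ is bounded for every $t>0$.
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:real} is positive for $t>-1$, so we only have to exclude non-real zeros. By approximation and Hurwitz's theorem we may assume that $g$ is continuous and that all $\sigma_j$ have compact support in $(0,\infty)$. Then $D_1$ is the determinant of a basis of a real function space $\Phi$.

Let $t$ be a non-real zero. By Andr\'eief's identity there is a non-zero complex $p\in\calP_{N_1-1}$ such that $f=(1+tg)p$ is orthogonal to $\Phi$ in $L^2(\sigma_1)$. Write $p=p_1p_2$, where $p_1$ is real with only real zeros and $p_2$ has no real zeros. A continuous argument of $(1+tg)p_2$ on $(0,\infty)$ has total variation less than $\pi(\deg p_2+1)$. So the average over $\vartheta\in[0,\pi)$ of the number of zeros of $\Re(e^{i\vartheta}(1+tg)p_2)$ is less than $\deg p_2+1$. Hence, for some $\vartheta$, the function $h=\Re(e^{i\vartheta}f)$ has at most $N_1-1$ zeros in $(0,\infty)$.

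Let $z_1,\ldots,z_{N_1-1}$ be the sign changes of $h$, completed by distinct points to the right of $\supp\sigma_1$. The function $q(x)=D_1(x,z_1,\ldots,z_{N_1-1})$ lies in $\Phi$ and vanishes exactly at the $z_i$, changing sign there. Thus $hq$ has constant sign on $\supp\sigma_1$ and vanishes at fewer than $N_1$ of its points. This contradicts $\int hq\ud\sigma_1=0$, and \eqref{eq:real} follows.

The variance bound is immediate. Finally, $\sum_le_l=\Ex\Sigma$. Since $e^{-g}\le1-g/2$ and $e^{tg}\le1+(e^t-1)g$, we obtain $\Ex e^{-\Sigma}\le e^{-\Ex\Sigma/2}$ and $\Ex e^{t\Sigma}\le\exp((e^t-1)\Ex\Sigma)$. The first bound shows that $\Ex\Sigma$ stays bounded, and the second completes the proof.
\end{proof}

\subsection{Monotonicity}
We write $X\preceq\tilde X$ if $\Ex\varphi(X)\le\Ex\varphi(\tilde X)$ for every bounded $\varphi$ which is non-decreasing in each coordinate $x_{j,l}$. We use Holley's inequality in the form of \cite[Theorem 2.2]{KR}: if probability densities $p,\tilde p$ with respect to a product measure satisfy $p(X)\tilde p(Y)\le p(X\wedge Y)\tilde p(X\vee Y)$ for all $X,Y$, then $p\preceq\tilde p$.

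\begin{lemma} \label{lem:mono}
Let $X$ and $\tilde X$ be Nikishin ensembles with the same numbers $N_j$ and with measures $f_j\ud\sigma_j$ and $\tilde f_j\ud\sigma_j$. If $f_j(x)\tilde f_j(y)\le f_j(y)\tilde f_j(x)$ for all $j$ and all $y<x$, then $X\preceq\tilde X$.
\end{lemma}

\begin{proof}
Ordered configurations are closed under $\wedge$ and $\vee$. The pair interactions $2\log(y-x)$ and $-\log(x+y)$ have positive mixed derivatives, namely $2(y-x)^{-2}$ and $(x+y)^{-2}$. Hence each factor of \eqref{eq:ens} satisfies Holley's condition.
\end{proof}

Fix the points with labels above $m<N_r$. The remaining points form a Nikishin ensemble with $m$ points on each level. Its measures are the restrictions of $e^{-V_j}\ud\sigma_j$ to $(0,x_{j,m+1})$, where
\begin{equation} \label{eq:field}
 V_j'(x)=\sum_{l>m}\frac2{x_{j,l}-x}+\sum_{l>m}\frac1{x_{j-1,l}+x}+\sum_{l>m}\frac1{x_{j+1,l}+x}.
\end{equation}
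All these terms push the points towards the origin. This gives an a priori bound for
\[
 S_j(s)=\sum_l\frac{s}{s+x_{j,l}},\qquad T_j=S_{j-1}+S_j+S_{j+1}.
\]
Note that $S_j$ is increasing and $\calN_j(s)\le2S_j(s)$.

\begin{lemma} \label{lem:virial}
Let $2p<N_j$ and fix all points except the first $2p$ of level $j$. Suppose that $\ud\sigma_j=x^{a_j}e^{-W}\ud x$ on $(0,x_{j,2p+1})$, where $W\in C^1[0,x_{j,2p+1}]$ and $W'\ge-\sum_{l>2p}1/x_{j,l}$. Then the conditional expectation of $T_j(x_{j,p})$ is at most $6p+2a_j$.
\end{lemma}

\begin{proof}
The free points $x_1<\cdots<x_{2p}$ have density proportional to $\Delta^2\prod_ix_i^{a_j}e^{-V(x_i)}$. Here $e^{-V}$, extended by zero beyond $x_{j,2p+1}$, is a Lipschitz function. The hypothesis on $W$ gives
\[
 V'(x)\ge\sum_{l>2p}\frac1{x_{j,l}-x}+\sum_l\frac1{x_{j-1,l}+x}+\sum_l\frac1{x_{j+1,l}+x}.
\]
Hence $xV'(x)\ge\max(0,T_j(x)-2p)$. The integral of $\Delta^2\prod_ix_i^{a_j}e^{-V(tx_i)}$ is proportional to $t^{-2p(2p+a_j)}$. Differentiating at $t=1$ and keeping only the terms with $i>p$, we get
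\[
 2p(2p+a_j)=\Ex\sum_ix_iV'(x_i)\ge p\,\big(\Ex T_j(x_p)-2p\big). \qedhere
\]
\end{proof}

If $\calN_j(s)<p$ and $\calN_{j-1}(s)\ge q$, then $T_j(x_{j,p})\ge q/2$. So, whenever Lemma~\ref{lem:virial} applies almost surely to level $j\ge2$,
\begin{equation} \label{eq:attract}
 \Pb\big(\calN_j(s)<p,\ \calN_{j-1}(s)\ge q\big)\le Cp/q,
\end{equation}
where $C$ depends only on $a_j$.

\section{The points with large labels} \label{sec:3}

Put $\xi_{j,l}=(l/\gamma_j)^{r+1}$. For $0<\eps<1/2$ let $M=\lceil\eps^{-3}\rceil$. We call a configuration \emph{$(\eps,m)$-regular} if $N_r\ge Mm$ and, for every $j$,
\begin{equation} \label{eq:reg}
 \Big|\log\frac{x_{j,l}}{\xi_{j,l}}\Big|\le\eps\quad(m<l\le Mm),\qquad\sum_{l>Mm}\frac1{x_{j,l}}\le\eps^2m^{-r}.
\end{equation}
This property depends only on the points with labels above $m$.

\begin{proposition} \label{prop:edge}
Assume \textup{(H)}. Let $k_n\to\infty$ with $k_n=o(L_n)$, and define $R_n$ by $\Ex_n\calN_1(R_n)=k_n$. Then
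\begin{equation} \label{eq:small}
 R_n=o(\delta_n),\qquad R_n\sup|W_{j,n}'|=o(k_n).
\end{equation}
Every subsequence has a further subsequence and a constant $c>0$ such that, with $\hat\tau_n=R_n(ck_n)^{-r-1}$,
\begin{equation} \label{eq:edge}
 \lim_{\eta\to0}\liminf_{n\to\infty}\Pb_n\big(X/\hat\tau_n\text{ is $(\eps,\lfloor\eta k_n\rfloor)$-regular}\big)=1
\end{equation}
for all sufficiently small $\eps$. If $\Ex_n\calN_1(xR_n)\sim k_nx^\rho$ for every $x>0$, then $c=1/\gamma_1$.
\end{proposition}

The proof occupies the rest of this section. We usually omit the index $n$. The number $R$ exists because $\Ex\calN_1$ is continuous and strictly increasing on $[0,\delta]$, and $\Ex\calN_1(\delta)\ge L$ for large $n$.

We first remove the rough factors $e^{-U_j}$. The event in (H1), taken for all $j$ at once, depends only on the points with labels above $L$. Sample these points from $\Pb_n$ conditioned on that event. Then sample the first $L$ points of each level from their conditional law, but with all $U_j$ replaced by $0$. Call the resulting measure $\Pb_n'$. The conditional densities change by a factor between $\exp(\pm2rL\max_j\sup|U_j|)$. Hence
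\begin{equation} \label{eq:TV}
 \|\Pb_n-\Pb_n'\|_{\mathrm{TV}}\to0 .
\end{equation}
We now work under $\Pb_n'$.

\subsection{Tightness}
For $2p\le L$ and large $n$ we have $\sum_{l>2p}1/x_{j,l}\ge L/\delta\ge\sup|W_j'|$. So Lemma~\ref{lem:virial} and \eqref{eq:attract} apply to every level. By Lemma~\ref{lem:real} and \eqref{eq:TV}, $\calN_1(R)/k\to1$ in probability.

If $\calN_j(R)<p$, then $T_j(R)\le T_j(x_{j,p})$. Take for $p$ a large multiple of $k$. By Lemma~\ref{lem:virial}, tightness of $\calN_j(R)/k$ implies tightness of $T_j(R)/k$, and hence of $\calN_{j+1}(R)/k$. By induction, every $S_j(R)/k$ is tight. In the other direction, \eqref{eq:attract} with $q$ a small multiple of $k$ and $p$ a much smaller one shows inductively that every $k/\calN_j(R)$ is tight. Finally, $S_1(R)\ge2LR/(R+\delta)$. Thus $R/\delta=O(k/L)$, and \eqref{eq:small} follows from (H2).

Rescale so that $R=1$, and let $\lambda_j^n=k^{-1}\sum_l\delta_{x_{j,l}}$. The measures $(1+x)^{-1}\lambda_j^n$ on the compact space $[0,\infty]$ have tight total masses. Along a subsequence they converge jointly in distribution to $(1+x)^{-1}\lambda_j+t_j\delta_\infty$, where $\lambda_j$ is a random measure on $[0,\infty)$. Almost surely $\lambda_j\neq0$. By Lemma~\ref{lem:real}, $\calN_1(x)/k$ has bounded mean and vanishing variance under $\Pb_n$. Passing to a further subsequence, we may therefore assume that $\lambda_1$ is deterministic, and that it is the vague limit of $\Ex_n\lambda_1^n$. Set
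\[
 s_j(z)=t_jz+\int\frac{z}{z+x}\ud\lambda_j(x),\qquad z\in\CC\setminus(-\infty,0],
\]
and $s_0=s_{r+1}=0$. Then $s_j(x)$ is the limit of $S_j(x)/k$ for $x>0$.

\subsection{Loop equations}

\begin{lemma} \label{lem:loop}
Almost surely, no $\lambda_j$ has an atom at the origin, and for all $v\in C_c^\infty((0,\infty))$
\begin{equation} \label{eq:loop}
 \iint\frac{v(x)-v(y)}{x-y}\ud\lambda_j(x)\ud\lambda_j(y)
 =\int v(x)\Big(2t_j+\frac{s_{j-1}(x)+s_{j+1}(x)}x\Big)\ud\lambda_j(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in C_c^\infty([0,\infty))$ be real with $v(0)=0$. Put
\[
 A_j=\sum_{l,l'}\frac{v(x_{j,l})-v(x_{j,l'})}{x_{j,l}-x_{j,l'}}+a_j\sum_l\frac{v(x_{j,l})}{x_{j,l}}
 -\sum_{i=j\pm1}\sum_{l,l'}\frac{v(x_{j,l})}{x_{j,l}+x_{i,l'}},
\]
where the diagonal terms of the first sum are $v'(x_{j,l})$. Let $\partial=\sum_lv(x_{j,l})\,\partial/\partial x_{j,l}$ and $S=\sum_iS_i(1)$. The two-variable kernels in $A_j$, and their derivatives along $\partial$, are $O((1+x)^{-1}(1+y)^{-1})$. Hence $|A_j|+|\partial A_j|\le C(S+S^2)$, and also $|\partial S|\le CS$.

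Take a smooth $\chi\ge0$ with compact support and let $\Theta=\chi(S/k)A_j/k^2$. Then $\Theta$ and $\partial\Theta$ are bounded uniformly in $n$. Condition on the points with labels above $L$. If $x_{j,L+1}\le\max\supp v$, then $S$ is at least a fixed multiple of $L$, so $\Theta\equiv0$ for large $n$. Otherwise the flow of $\partial$ preserves the set of configurations compatible with the conditioning. Changing variables along this flow and differentiating gives
\[
 \Ex'\Big[\partial\Theta+\Theta A_j-\Theta\sum_lv(x_{j,l})W_j'(x_{j,l})\Big]=0 .
\]
By \eqref{eq:small} the last term is $o(k^2)$. Dividing by $k^2$, we find $\Ex'[\chi(S/k)(A_j/k^2)^2]\to0$. Since $S/k$ is tight, $A_j/k^2\to0$ in probability.

If $v$ vanishes near $0$, the kernels multiplied by $(1+x)(1+y)$ are continuous on $[0,\infty]^2$. We may pass to the limit, and obtain \eqref{eq:loop}. The term $2t_j$ comes from the mass at infinity in the first sum. A countable dense set of $v$ suffices.

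Now let $v(x)=x\chi_0(x/\eps)$, where $\chi_0$ is a smooth cutoff equal to $1$ near $0$, and add the relations for all $j$. The cross terms combine into the kernel $(v(x)+v(y))/(x+y)$, which is continuous also at $(0,0)$. So we may again let $n\to\infty$. As $\eps\to0$ both kernels tend to the indicator function of $(0,0)$, and they remain $O((1+x)^{-1}(1+y)^{-1})$. With $m_j=\lambda_j(\{0\})$ we get $\sum_jm_j^2-\sum_jm_jm_{j+1}=0$. This quadratic form is positive definite, so all $m_j$ vanish.
\end{proof}

\subsection{The behaviour at the origin}

\begin{lemma} \label{lem:puiseux}
There is a constant $c>0$ such that almost surely, as $x\to0$,
\[
 s_j(x)\sim c\,\frac{\gamma_j}{\gamma_1}\,x^\rho,\qquad\lambda_j([0,x])\sim c\,\gamma_jx^\rho,\qquad1\le j\le r .
\]
Moreover, $\lambda_j$ is absolutely continuous near the origin.
\end{lemma}

\begin{proof}
First, $0\in\supp\lambda_j$. Otherwise let $b=\min\supp\lambda_j>0$, and take $v\ge0$ which is non-increasing on $[b,\infty)$ with $v'(b)<0$. The left-hand side of \eqref{eq:loop} would be negative and the right-hand side non-negative.

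Next we show that
\[
 H_j(z)=s_j(-z)\big(s_j(-z)-s_{j-1}(z)-s_{j+1}(z)\big),\qquad\Im z\ne0,
\]
extends holomorphically across $(0,\infty)$. Let $I\subset(0,\infty)$ be a compact interval and let $\varphi\in C_c^\infty((0,\infty))$ equal $1$ near $I$. Put $\mathcal C(z)=\int(z-x)^{-1}\ud\lambda_j(x)$ and $B(z)=(s_{j-1}(z)+s_{j+1}(z))/z$. We apply \eqref{eq:loop} to $v(x)=\varphi(x)/(z-x)$. Modulo functions of $z$ holomorphic near $I$, its left-hand side is $\mathcal C^2$ and its right-hand side is $(2t_j+B)\mathcal C$. Since $s_j(-z)=z(\mathcal C(z)-t_j)$, the claim follows.

Let $g_j(z)=s_j((-1)^jz)$ and $y_j=g_j-g_{j+1}$ for $0\le j\le r$. The function $g_j$ can be singular only on one half-line, and $g_{j\pm1}$ are holomorphic across that half-line. Hence so are
\[
 y_{j-1}+y_j=g_{j-1}-g_{j+1},\qquad y_{j-1}y_j=-g_j(g_j-g_{j-1}-g_{j+1})-g_{j-1}g_{j+1}.
\]
On the positive half-line we group the $y_j$ into the pairs $(y_0,y_1),(y_2,y_3),\ldots$, and on the negative one into $(y_1,y_2),(y_3,y_4),\ldots$. An unpaired $y_0=-g_1$ or $y_r=g_r$ is holomorphic across the half-line in question. Therefore the coefficients of the polynomial $\prod_j(t-y_j(z))$ are holomorphic in $\CC\setminus\{0\}$.

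We have $|s_j(z)|\le2s_j(|z|)\,|z|/|\Im z|$. Apply the sub-mean value inequality to the logarithm of the modulus of each coefficient, on the disc with centre $z$ and radius $|z|/2$. It shows that the coefficients are bounded near $0$, so they are holomorphic there. Consequently each $y_j$, and then each $s_j$, is given near $0$ by a convergent Puiseux series.

The leading exponent of $s_j$ is positive because $\lambda_j(\{0\})=0$. It is at most $1$ because $s_j(x)/x$ is positive and non-increasing. Let $\kappa\in(0,1]$ be the smallest of these exponents and let $c_j=\lim_{x\to0}x^{-\kappa}s_j(x)$. The $c_j$ are non-negative and not all zero.

Near the origin $\lambda_j$ has the real analytic density $\Im s_j(-x+i0)/(\pi x)$. It does not vanish identically, as $0\in\supp\lambda_j$. Since $H_j$ is real on $(0,\infty)$, we conclude that
\[
 2\Re s_j(-x+i0)=s_{j-1}(x)+s_{j+1}(x)
\]
for small $x>0$. The leading terms give $2c_j\cos\pi\kappa=c_{j-1}+c_{j+1}$ for $1\le j\le r$, with $c_0=c_{r+1}=0$. A non-negative eigenvector of this tridiagonal matrix is its Perron vector. Hence $\kappa=\rho$ and $c_j=c\gamma_j/\gamma_1$ for some $c>0$. The density of $\lambda_j$ is then asymptotic to $c\gamma_j\rho x^{\rho-1}$. The number $c$ is not random because $\lambda_1$ is not.
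\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
We have already proved \eqref{eq:small}, and the last assertion follows from $\lambda_1([0,x])=x^\rho$. For \eqref{eq:edge} we may assume, by Skorokhod's theorem, that the measures converge almost surely. Fix an outcome and $\eps$. Let $\eta$ be small and $m=\lfloor\eta k\rfloor$. By Lemma~\ref{lem:puiseux}, uniformly for $m<l\le Mm$,
\[
 \calN_j\big(e^{\pm\eps}\hat\tau\xi_{j,l}\big)/l=e^{\pm\eps\rho}+o(1)
\]
as $n\to\infty$ and then $\eta\to0$. This gives the first condition in \eqref{eq:reg} for $X/\hat\tau$.

The points of level $j$ with labels above $Mm$ then exceed $x_*=\hat\tau\xi_{j,Mm}/2$. Lemma~\ref{lem:puiseux} gives $S_j(x_*)\le CMm$, where $C$ depends only on $r$. Thus
\[
 \sum_{l>Mm}\frac{\hat\tau}{x_{j,l}}\le\frac{2\hat\tau S_j(x_*)}{x_*}\le C'(Mm)^{-r}\le C'\eps^3m^{-r},
\]
which is the second condition if $\eps<1/C'$. Fatou's lemma and \eqref{eq:TV} finish the proof.
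\end{proof}

\section{Comparison of two ensembles} \label{sec:4}

\begin{lemma} \label{lem:sandwich}
Let $\eps$ be sufficiently small, depending only on $r$. Let $Y$ and $\tilde Y$ be the points with labels above $m$ of two $(\eps,m)$-regular configurations. Let $X$ and $\tilde X$ be the first $m$ points of each level, distributed according to the conditional laws given $Y$ and $\tilde Y$. Suppose that on the corresponding intervals the measures are $x^{a_j}e^{-W_j}\ud x$ and $x^{a_j}e^{-\tilde W_j}\ud x$, with $|W_j'|,|\tilde W_j'|\le\eps^2m^{-r}$. Then $X\preceq e^{3\eps}\tilde X$.
\end{lemma}

\begin{proof}
By homogeneity, $e^{3\eps}\tilde X$ has the conditional law given the points $z_{j,l}=e^{3\eps}\tilde y_{j,l}$, with potentials $\tilde W_j(e^{-3\eps}x)$. For $m<l\le Mm$ we have $z_{j,l}\ge e^\eps y_{j,l}$. In particular $z_{j,m+1}>y_{j,m+1}$.

Let $0<x<y_{j,m+1}$. We compare the derivatives \eqref{eq:field} for $(y_{i,l})$ and for $(z_{i,l})$. Every term with $l\le Mm$ is larger for $y$ than for $z$. The terms of level $j$ with $l\le2m$ alone give a margin of
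\[
 \sum_{m<l\le2m}\Big(\frac2{y_{j,l}-x}-\frac2{z_{j,l}-x}\Big)\ge\sum_{m<l\le2m}\Big(\frac2{y_{j,l}}-\frac2{z_{j,l}}\Big)\ge c_r\eps m^{-r},
\]
where $c_r>0$ depends only on $r$. For $l>Mm$ we have $z_{j,l}\ge2x$. So the terms of $z$ with $l>Mm$ add up to at most $6\eps^2m^{-r}$. The two potentials contribute at most $2\eps^2m^{-r}$.

If $8\eps\le c_r$, the weight of level $j$ in $e^{3\eps}\tilde X$, divided by its weight in $X$, is therefore non-decreasing on $(0,y_{j,m+1})$. The latter weight vanishes outside this interval. Now apply Lemma~\ref{lem:mono}.
\end{proof}

For random configurations, let $d(X,\tilde X)$ be the infimum of all $\eps>0$ such that
\[
 \Pb\big(x_{j,l}\le t_{j,l}\text{ for all $j$ and $l\le1/\eps$}\big)\le\Pb\big(\tilde x_{j,l}\le e^\eps t_{j,l}\text{ for all $j$ and $l\le1/\eps$}\big)+\eps
\]
for all $t_{j,l}>0$, and the same holds with $X$ and $\tilde X$ interchanged. In logarithmic coordinates this is a L\'evy distance. It is invariant under simultaneous dilations. For sequences with $N_r\to\infty$ it metrizes convergence of finite-dimensional distributions, and Cauchy sequences converge.

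\begin{proposition} \label{prop:comp}
Let $(X_n)$ and $(\tilde X_n)$ satisfy \textup{(H)} with the same exponents, and let $k_n$ be admissible in Proposition~\ref{prop:edge} for both. Along a subsequence for which \eqref{eq:edge} holds for both, with scales $\hat\tau_n$ and $\tilde\tau_n$, we have
\[
 d(X_n/\hat\tau_n,\tilde X_n/\tilde\tau_n)\to0 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:TV} we may use the modified measures of Section~\ref{sec:3}. Fix a small $\eps$. Choose $\eta$ so that, with $m=\lfloor\eta k_n\rfloor$, each rescaled configuration is $(\eps,m)$-regular with probability at least $1-\eps$ for large $n$. Since $m\le L_n$, the conditional laws given the points with labels above $m$ do not involve the $U_j$. By \eqref{eq:small} the rescaled potentials have derivatives $o(k_n^{-r})=o(m^{-r})$. So Lemma~\ref{lem:sandwich} applies, in both directions, to every pair of regular outer configurations. Averaging over these configurations shows that the distance is at most $3\eps$ for large $n$.
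\end{proof}

\section{The Jacobi--Pi\~neiro ensemble} \label{sec:5}

\begin{lemma} \label{lem:muntz}
Let $\ud\sigma_j=x^{a_j}\ud x$ on $(0,\infty)$ for $j\ge2$. Suppose that
\begin{equation} \label{eq:nested}
 \alpha_i-\alpha_j\notin\ZZ,\qquad\alpha_i+n_i<\alpha_j+n_j+1\qquad(i>j).
\end{equation}
Then $D_1$ is a non-zero constant times the determinant of the functions $x^{\alpha_i-\alpha_1+l}$, where $1\le i\le r$ and $0\le l<n_i$.
\end{lemma}

\begin{proof}
We show by descending induction that $D_j$ corresponds in this way to the exponents $\alpha_i-\alpha_j+l$ with $i\ge j$. Restrict $\sigma_{j+1}$ to $[\eps,1/\eps]$. The integrals in \eqref{eq:rec} become $\int_\eps^{1/\eps}y^\beta(x+y)^{-1}\ud y$, where $\beta=\alpha_i-\alpha_j+l$ and $i>j$. By \eqref{eq:a} and \eqref{eq:nested}, $\beta$ is a non-integer in $(-1,n_j)$. Let $q=\lceil\beta\rceil$. Modulo $\calP_{n_j-1}$ we may replace $(x+y)^{-1}$ by $(-x/y)^q(x+y)^{-1}$. The new integral converges, as $\eps\to0$, to a non-zero multiple of $x^\beta$. The claim follows by monotone convergence in the definition of $D_j$.
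\end{proof}

Fix integers $p_j\ge0$ such that $\alpha_j+p_j$ is strictly decreasing in $j$. The \emph{reference ensemble} $X^*_n$ has $n_j=n+p_j$, the measure $x^{a_1}\ud x$ on $(0,1)$ on the first level, and the measures $x^{a_j}\ud x$ on $(0,\infty)$ on the others. Put $N=N_1$ and $\tau_n^*=(Nn_1\cdots n_r)^{-1}$. The computations below are of a standard type; compare \cite{Bor,FW,KZ} for (a) and \cite{NVA} for (b).

\begin{proposition} \label{prop:ref}
The reference ensemble is well defined and has the following properties.
\begin{enumerate}[(a)]
\item For $x,y>0$ we have $\tau_n^*K_n(\tau_n^*x,\tau_n^*y)(\tau_n^*y)^{a_1}\to\calK(x,y)$. On bounded sets the left-hand side is $O(x^{-b/3}y^{2b/3-1})$ uniformly in $n$, where $b=1+\min_j\alpha_j$.
\item The measures $N^{-1}K_n(x,x)\ud\sigma_1$ converge weakly to a measure $\nu^*$ which satisfies $\nu^*([0,s])\sim\gamma_1(s/r^r)^\rho$ as $s\to0$.
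\item Condition \textup{(H)} holds with $\delta_n=1$ and any $L_n\to\infty$ such that $L_n=o(n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let
\[
 Q(u)=\prod_{i=0}^{N-1}(u-i)\Big/\prod_{j=1}^r\prod_{l=0}^{n_j-1}(u+\alpha_j+l+1).
\]
We claim that for $x,y\in(0,1)$
\begin{equation} \label{eq:dbl}
 K_n(x,y)y^{a_1}=\frac1{(2\pi i)^2}\oint\!\!\oint\frac{Q(u)}{Q(v)}\,\frac{x^vy^{-u-1}}{u-v}\ud u\ud v .
\end{equation}
The $v$-contour is the boundary of the rectangle $-b/3\le\Re v\le N-\frac12$, $|\Im v|\le1$. The $u$-contour is the boundary of $-n-c_0\le\Re u\le-2b/3$, $|\Im u|\le1$. Here $c_0$ is a large constant with $c_0-\alpha_j\notin\ZZ$, so that all poles of $Q$ are enclosed.

Suppose first that no difference $\alpha_i-\alpha_j$, $i\ne j$, is an integer. Then $Z<\infty$ by Lemma~\ref{lem:muntz}. The right-hand side of \eqref{eq:dbl} is a linear combination of the products $x^iy^{\alpha_j+l}$ with $i<N$ and $l<n_j$. Integration against $y^m\ud y$, for $0\le m<N$, replaces $y^{-u-1}$ by $(m-u)^{-1}$. Since $Q(m)=0$, the only pole outside the $u$-contour is $u=v$, and the result is $x^m$. These two properties characterize the kernel. For the remaining exponents, the weight in \eqref{eq:ens} is at most the sum of the weights belonging to the vertices of a small cube around $(a_1,\ldots,a_r)$. We choose these vertices generic. Then $Z<\infty$, and \eqref{eq:dbl} extends by dominated convergence.

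(a) With $G(u)=\prod_j\Gamma(u+\alpha_j+1)/\Gamma(-u)$ we have $Q(u)=C_n(\tau_n^*)^uG(u)E_n(u)$, where
\[
 E_n(u)=\frac{\Gamma(N-u)N^u}{\Gamma(N)}\prod_j\frac{\Gamma(n_j+\alpha_j+1)\,n_j^u}{\Gamma(u+n_j+\alpha_j+1)} .
\]
By Stirling's formula $E_n\to1$. Moreover, $|E_n(u)|\le e^{C(1+|u|)}$ and $|E_n(v)|^{-1}\le e^{C(1+|v|)}$ on the respective contours, while $G(u)$ and $1/G(v)$ decay faster than any exponential along them. This gives the stated bound. It also shows that the limit is \eqref{eq:dbl} with $G$ in place of $Q$ and with infinite loops. Writing $(u-v)^{-1}=-\int_0^1t^{v-u-1}\ud t$ turns the limit into \eqref{eq:G}.

(b) Let $p\ge1$. Integrate $x^p$ against the diagonal of \eqref{eq:dbl}, and evaluate the $u$-integral by the residues at $u=v$ and $u=v+p$. This gives
\[
 \int_0^1x^pK_n(x,x)\ud\sigma_1=\frac1{2\pi ip}\oint\frac{Q(v+p)}{Q(v)}\ud v .
\]
The enclosed poles are $N-p,\ldots,N-1$. Substituting $v=Nt$, we see that the $p$th moment of the normalized measure tends to
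\[
 m_p=\frac1p\operatorname*{Res}_{t=1}\varphi(t)^p,\qquad\varphi(t)=\frac{t^{r+1}}{(t-1)(t+1/r)^r}.
\]
So the weak limit $\nu^*$ exists. By Lagrange inversion, $t(z)=1+\sum_pm_pz^{-p}=\int\frac z{z-x}\ud\nu^*(x)$ solves $\varphi(t(z))=z$. For $z=-s<0$ we have $0<t<1$, and therefore $t(-s)\sim(s/r^r)^\rho$ as $s\to0$. Karamata's Tauberian theorem for Stieltjes transforms \cite[Theorem 1.7.4]{BGT} yields (b).

(c) Condition (H2) holds with $W_j=U_j=0$. Condition (H1) follows from $\calN_1(1)=N$ by applying \eqref{eq:attract} to one level after another.
\end{proof}

By (a) and Hadamard's inequality, the correlation functions of the first level of $X_n^*/\tau_n^*$ converge with an integrable bound. So this level converges in distribution to the determinantal process with kernel $\calK$, and $\Ex\calN_1(s\tau_n^*)\to\Lambda(s)$. The function $x\calK(x,x)=\int_0^x\phi\psi\ud t$ is non-negative and real analytic on $(0,\infty)$, and it is not identically zero. Hence $\Lambda$ is strictly increasing. The limit law of the first point has a continuous distribution function $\mathcal F$. Taking $t=-1$ in \eqref{eq:real} gives the first of the inequalities
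\begin{equation} \label{eq:first}
 1-e^{-\Lambda}\le\mathcal F\le\Lambda ,
\end{equation}
and the second is Markov's inequality.

\section{The scaling limit of the Christoffel--Darboux kernel} \label{sec:6}

We shall twice use the following consequence of a diagonal argument. Suppose that $N_1^{-1}\Ex_n\calN_1$ converges vaguely to $\nu$, where $\nu([0,s])\sim C_0s^\rho$. If $k_n/N_1\to0$ slowly enough, then $\Ex_n\calN_1(xR_n)\sim C_0N_1(xR_n)^\rho\sim k_nx^\rho$ for every $x>0$. If such a sequence $k_n$ is admissible in Proposition~\ref{prop:edge}, then $c=1/\gamma_1$ and
\begin{equation} \label{eq:scale}
 \hat\tau_n\sim\big(\gamma_1/(C_0N_1)\big)^{r+1}.
\end{equation}
For the reference ensemble the right-hand side is $r^rN^{-r-1}\sim\tau_n^*$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{Step 1: the limit $X^\infty$.} Take any two sequences of indices $n_i,n_i'\to\infty$. Apply Proposition~\ref{prop:comp} to the two reference sequences, with a common slowly growing $k_i$. Along a subsequence there are $\kappa_i>0$ such that
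\[
 d\big(X^*_{n_i}/\tau^*_{n_i},\,\kappa_iX^*_{n_i'}/\tau^*_{n_i'}\big)\to0 .
\]
By \eqref{eq:first}, $\mathcal F>0$ and $\mathcal F(0+)=0$. Looking at the first point, we see that $\kappa_i$ cannot accumulate at $0$ or $\infty$. A limit point $\kappa$ satisfies $\mathcal F(x)=\mathcal F(x/\kappa)$, so $\kappa=1$. Hence $X_n^*/\tau_n^*$ is a Cauchy sequence for $d$. We let $X^\infty$ be its limit. Its first level is determinantal with kernel $\calK$.

\emph{Step 2: finite-dimensional distributions.} Let $(X_n)$ satisfy (H), and let $k_n$ be any admissible sequence. Choose integers $n'=n'(n)$ such that $k_n/n'\to0$ so slowly that \eqref{eq:scale} applies to $X^*_{n'}$. By Proposition~\ref{prop:ref}(c), $k_n$ is admissible for $X^*_{n'}$. Proposition~\ref{prop:comp} and Step 1 show that every subsequence has a further subsequence along which \eqref{eq:edge} holds and $d(X_n/\hat\tau_n,X^\infty)\to0$.

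Along it, $\calN_1(s\hat\tau_n)$ converges in distribution. By Lemma~\ref{lem:real} its mean converges too, to $\Lambda(s)$. As $\Lambda$ is strictly increasing, we get $\hat\tau_n\sim\tau_n$. Consequently $d(X_n/\tau_n,X^\infty)\to0$ along the full sequence. By \eqref{eq:small} we also have
\begin{equation} \label{eq:flat}
 \tau_n=o(\delta_n),\qquad\tau_n\sup|W_{j,n}'|\to0 .
\end{equation}

\emph{Step 3: tails.} Let $m_n\to\infty$ be arbitrary, and use Step 2 with $k_n=\min(m_n,\sqrt{L_n})$. An $(\eps,m)$-regular configuration satisfies $\sum_{l>m}1/x_{j,l}\le Cm^{-r}$. So \eqref{eq:edge} and $\hat\tau_n\sim\tau_n$ give $\sum_{l>m_n}\tau_n/x_{j,l}\to0$ in probability. Together with Step 2 this proves (a).

\emph{Step 4: the kernel.} Rescale so that $\tau_n=1$. The product $K_n\sigma_{1,n}'$ does not change when $\sigma_{1,n}$ is multiplied by a constant. By \eqref{eq:flat} we may therefore assume that $\sigma_{1,n}'(t)t^{-a_1}\to1$ uniformly on bounded sets.

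Let $(x_n,y_n)\to(x,y)\in\CC\times(0,\infty)$, and fix a compact interval $I\subset(0,y)$. In \eqref{eq:Kexp} we may replace $\omega_i$ and $F$ by
\[
 \omega_i(t)=\prod_{l\ne i}\frac{x_{1,l}-t}{x_{1,l}+1},\qquad F(t)=\prod_l\frac{x_{2,l}+1}{x_{2,l}+t},
\]
because the normalizing factors cancel. These products depend continuously on $(1/x_{j,l})\in\ell^1$, locally uniformly in $t$. Almost surely no point $x^\infty_{1,l}$ is an endpoint of $I$. Hence, by (a), the sum in \eqref{eq:Kexp} at $(x_n,y_n)$ converges in distribution to the corresponding expression for $X^\infty$.

It remains to check uniform integrability. Put $\Sigma=\sum_l(1+x_{1,l})^{-1}$. The sum has at most $C\Sigma$ terms, and $|\omega_i(z)|\le e^{|z|\Sigma}$. For $t\in I$ and large $n$ we have $F(y_n)\le F(t)$. Furthermore,
\[
 \frac1{|I|}\int_I\log\frac{|s-t|}{s+1}\ud t\ge-\frac C{s+1},\qquad s>0,
\]
so Jensen's inequality gives $\int_I\omega_i^2\ud\sigma_{1,n}\ge C^{-1}e^{-C\Sigma}$. The whole sum is thus bounded by $Ce^{C\Sigma}$. By (a), $\Sigma$ is tight, and Lemma~\ref{lem:real} shows that all its exponential moments are bounded.

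Therefore $K_n(x,y)\sigma_{1,n}'(y)$ converges locally uniformly to a limit which depends only on the law of $X^\infty$ and is entire in $x$. The reference ensemble satisfies (H) and has $\tau_n\sim\tau_n^*$. By Proposition~\ref{prop:ref}(a) the limit is $\calK(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\delta_n\to0$ slowly and put $L_n=\lfloor N_1\delta_n^\theta/2\rfloor$. Then $L_n\to\infty$, and (H1) follows from \eqref{eq:theta}. Condition (H2) holds with $U_j=0$, because $N_1\delta_n=o(L_n)$.

For the second assertion take $k_n=N_1\delta_n=o(L_n)$. If $\delta_n$ tends to zero slowly enough, then \eqref{eq:scale} applies. We saw in Step 2 that $\tau_n\sim\hat\tau_n$.
\end{proof}

\section{Examples} \label{sec:7}

Condition (H1) is usually checked in the following way. Given the other levels, level $j$ is an orthogonal polynomial ensemble whose measure is $\sigma_j$ times a non-increasing function. By Lemma~\ref{lem:mono} with $r=1$,
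\begin{equation} \label{eq:dom}
 x_j\preceq\text{the orthogonal polynomial ensemble of $\sigma_j$ with $N_j$ points}.
\end{equation}
We also recall that the classical Christoffel--Darboux kernel of a determinate measure $\sigma$ increases on the diagonal to $1/\sigma(\{x\})\in(0,\infty]$, see \cite[Corollary 2.6]{ST}. A measure with a finite exponential moment is determinate.

\subsection{Nikishin systems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Section~\ref{sec:ker}, $K_{\vec n}$ is the kernel of \eqref{eq:ens} with $N_j=n_j+\cdots+n_r$. Fix a small $s>0$. In the ensemble on the right of \eqref{eq:dom}, the mean number of points in $(0,s]$ tends to infinity, by monotone convergence. By Lemma~\ref{lem:real} and \eqref{eq:dom}, $\calN_j(s)\to\infty$ in probability.

For each $L$ choose $\delta(L)\le1/L$ such that $|\log(h_j/h_j(0+))|\le L^{-2}$ on $(0,\delta(L)]$ for all $j$. If $L_n\to\infty$ slowly enough, then (H) holds with $\delta_n=\delta(L_n)$ and constant $W_j$. Now apply Theorem~\ref{thm:B}(b).
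\end{proof}

\'Swiderski and Van Assche \cite[Problem 5.3]{SVA} asked whether the classical limit $1/\mu(\{x\})$ persists for multiple orthogonal polynomials. For our systems it does.

\begin{proposition}
In the setting of Theorem~\ref{thm:A}, $K_{\vec n}(x,x)\to1/\mu(\{x\})$ for every $x>0$.
\end{proposition}

\begin{proof}
The number $K_{\vec n}(x,x)\mu(\{x\})$ is the probability that the first level has a point at $x$, so it is at most $1$. For the lower bound we integrate first over level $1$ in \eqref{eq:Kdef}. The extremal property of classical Christoffel functions gives
\[
 K_{\vec n}(x,x)=\Ex\max_{p\in\calP_{N_1-1}}\frac{p(x)^2F(x)}{\int p^2F\ud\mu},\qquad F(t)=\prod_l(t+x_{2,l})^{-1}.
\]
Take $p(t)=q(t)\prod_{l\text{ odd}}(t+x_{2,l})$ with $\deg q\le N_1/2-2$, and let $B=p^2F/q^2$. Then
\[
 \frac{tB'(t)}{B(t)}=\sum_l(-1)^{l-1}\frac t{t+x_{2,l}}\in[0,1],
\]
so that $B(t)/B(x)\le\max(1,t/x)$. Hence $K_{\vec n}(x,x)$ is at least the classical kernel of order $\lfloor N_1/2\rfloor-1$ of the measure $\max(1,t/x)\ud\mu(t)$, evaluated at $(x,x)$. This tends to $1/\mu(\{x\})$.
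\end{proof}

\subsection{Jacobi--Pi\~neiro type weights and Muttalib--Borodin ensembles}
Let $\mu$ have a finite exponential moment, and let $\ud\mu=x^{\alpha_1}h(x)\ud x$ near the origin, with $0<h(0+)<\infty$. Consider the weights $w_j=x^{\alpha_j-\alpha_1}$, where the exponents satisfy \eqref{eq:a}, and multi-indices satisfying \eqref{eq:nested} with $n_r\to\infty$. By Lemma~\ref{lem:muntz}, their kernel is that of a Nikishin ensemble with $\sigma_1=\mu$ and $\ud\sigma_j=x^{a_j}\ud x$ for $j\ge2$. As above, $\calN_1(s)\to\infty$ in probability, and \eqref{eq:attract} carries this to the other levels. So (H) holds, and the conclusion of Theorem~\ref{thm:A} is valid for these weights. This covers Jacobi--Pi\~neiro polynomials and multiple Laguerre polynomials of the first kind, with the common factor of the weights replaced by a general measure.

The choice $\alpha_j=\alpha+(j-1)/r$, with multi-indices on the stepline, gives the Muttalib--Borodin ensemble
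\[
 \frac1Z\prod_{k<l}(x_l-x_k)\big(x_l^{1/r}-x_k^{1/r}\big)\prod_{l=1}^n\ud\mu(x_l).
\]
We may also take $\ud\mu=x^\alpha e^{-nV(x)}\ud x$, with $V$ of class $C^1$ near the origin. Suppose that the mean empirical measure converges to $\nu$ with $\nu([0,s])\sim C_0s^\rho$. Then \eqref{eq:theta} holds on the first level for every $\theta>\rho$, by Lemma~\ref{lem:real}. By \eqref{eq:attract} it passes to each next level with a slightly larger $\theta$. Theorems~\ref{thm:B} and \ref{thm:C} give the Meijer $G$-kernel at the scale $(\gamma_1/(C_0n))^{r+1}$. This extends the hard edge limits of \cite{KM,Mol} to potentials which need not be analytic, one-cut or regular.

\subsection{The Cauchy matrix chain} \label{sec:chain}
Let $N_1=\cdots=N_r=n$ and $\ud\sigma_{j,n}=x^{a_j}e^{-nV_j(x)}\ud x$. Suppose that $V_j\in C^1[0,\infty)$ and $V_j'\ge c>0$. By \eqref{eq:dom} and Lemma~\ref{lem:mono}, each level is dominated by the Laguerre ensemble with weight $x^{a_j}e^{-ncx}$. The Marchenko--Pastur law of that ensemble gives $(0,s]$ a mass of order $\sqrt s$. So \eqref{eq:theta} holds with $\theta=2/3$, and Theorem~\ref{thm:C} gives (H).

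By Theorem~\ref{thm:B}, for every length $r$ the smallest eigenvalues of all $r$ matrices, divided by $\tau_n$, converge jointly to $X^\infty$, independently of the potentials. For $r=2$ and $r=3$ the Laguerre case $V_j(x)=x$ was computed in \cite{BGS} and \cite{BB}. For these two lengths $X^\infty$ is therefore, up to a dilation, the multi-level Meijer $G$ point field found there.

\end{document}
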